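\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{{\mathbf{C}}}
\newcommand{\G}{{\mathbf{G}}}
\newcommand{\N}{{\mathbf{N}}}
\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\Q}{{\mathbf{Q}}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\I}{{\mathcal{I}}}
\newcommand{\B}{{\mathcal{B}}}
\newcommand{\p}{{\mathfrak{p}}}
\newcommand{\OS}{{\mathcal O}_S}
\newcommand{\st}{{\mathrm{Stab}}}
\newcommand{\supp}{{\mathrm{Supp}\,}}
\newcommand{\den}{{\mathrm{den}}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{klem}[equation]{Key Lemma}
\newtheorem{cl}[equation]{\it Claim}
\newtheorem{ex}[equation]{Example}
\numberwithin{equation}{section}
\newenvironment{pf}{{\it Proof.}\ }{\hfill{\it Q.E.D.}\par\vskip10pt}

\title{Pisot's Problem for Holonomic Sequences and Erd\H{o}s' Problem for Polarized Semi-Abelian Varieties}
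\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Pisot conjectured, and Pourchet and van der Poorten proved, that an integral quotient of two linear recurrences is again a linear recurrence. We prove this over number fields for recurrences with polynomial coefficients: an $S$-integral Hadamard quotient of two $D$-finite series is $D$-finite. Integrality on a set of positive upper density suffices, up to passing to an arithmetic progression. We deduce Dimitrov's conjecture on Hadamard quotients of algebraic functions over number fields.

The proof rests on an estimate for subvarieties of codimension two. A second estimate of this kind solves the support problem of Corvaja and Noguchi for polarized semi-abelian varieties, provided that their cyclic group is replaced by a group of sufficiently large rank.
\end{abstract}

\section{Introduction and main results.}

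We study what can be said of two arithmetic recurrences when the terms of one divide the terms of the other. Throughout, $k$ is a number field and $\OS$ is a ring of $S$-integers in $k$.

For linear recurrences with constant coefficients this is Pisot's problem. Pourchet \cite{pou} and van der Poorten \cite{vdp} showed that the quotient is a recurrence of the same kind if all its terms lie in $\OS$, and Corvaja and Zannier \cite{cz} treated the case where infinitely many terms do. Corvaja and Noguchi \cite{cn} turned the latter result into a unicity theorem for polarized tori, parallel to their theorem on entire curves. Their arithmetic theorem has two restrictions: the group is a torus, and one has to compare ideals rather than their supports. We go beyond each of them.

A sequence $a$ is {\it holonomic} if
$$p_0(n)a(n)+p_1(n)a(n+1)+\cdots+p_s(n)a(n+s)=0$$
for all large $n$, with polynomials $p_i$ not all zero. Equivalently, $\sum a(n)x^n$ is $D$-finite. The coefficients of algebraic functions, of $E$-functions and of $G$-functions are holonomic. The torus is now replaced by a linear algebraic group, in general not commutative.

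Our first result is the following, where $\den$ is the logarithmic size of the denominator outside $S$ (cf.\ \S2).

\begin{thm}\label{main}
Let $a$ and $b$ be holonomic sequences with values in $k$.
\begin{enumerate}
\item[{\rm (i)}] If $b(n)\neq0$ and $a(n)/b(n)\in\OS$ for all large $n$, then $a/b$ is holonomic.
\item[{\rm (ii)}] In general there is an integer $q\geq1$ such that on each residue class modulo $q$ one of the following holds.
\begin{enumerate}
\item[{\rm (a)}] $b(n)=0$ for all large $n$.
\item[{\rm (b)}] $a(n)=b(n)c(n)$ for all large $n$, with $c$ holonomic.
\item[{\rm (c)}] For every $\rho>0$ there is an $\epsilon>0$ such that $b(n)\neq0$ and
$$\den\bigl(a(n)/b(n)\bigr)\geq\epsilon n$$
for all $n$ in the class outside a set of upper density at most $\rho$.
\end{enumerate}
\end{enumerate}
\end{thm}

{\bf N.B.} (i) Nothing is assumed about dominant roots, growth or singularities. Quotients of holonomic sequences were studied by Bellagh and B\'ezivin \cite{bb}, and Dimitrov \cite{dim} obtained partial results when $\sum a(n)x^n$ is algebraic and $b$ has constant coefficients. As far as we know, Theorem \ref{main} (i) is new even in that case.

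(ii) One may multiply $a(n)$ by $\prod_{j\leq n}p(j)$, where $p$ is a polynomial without zeros in $\N$. Hence $a/b$ is holonomic if and only if some product of this form clears its denominators.

(iii) If $a(n)/b(n)\in\OS$ on a set of positive upper density, then (b) holds on some class. Unlike \cite{cz}, our method does not reach arbitrary infinite sets.

\begin{cor}\label{cor}
{\rm (i)} Let $a,b$ be holonomic, and suppose that $a(n)$ and $b(n)$ generate the same non-zero fractional ideal of $\OS$ for all large $n$. Then $a/b$ is eventually a geometric progression on each class modulo some $q$.

{\rm (ii)} Let $\sum a(n)x^n\in k[[x]]$ be algebraic and let $\sum b(n)x^n\in k[[x]]$ be rational. If $b(n)\neq0$ and $a(n)/b(n)\in\OS$ for all $n$, then $\sum\frac{a(n)}{b(n)}x^n$ is algebraic.
\end{cor}

Part (ii) is the number field case of a conjecture of Dimitrov \cite{dim}, who proved it under additional hypotheses such as a simple dominant root of $b$.

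\medskip
We turn to supports. Erd\H{o}s asked whether the prime divisors of the numbers $x^n-1$ determine $x$. This was settled by Corrales-Rodrig\'a\~nez and Schoof \cite{crs}, and the analogue for orders of points on abelian varieties by Larsen \cite{lar}. Corvaja and Noguchi \cite{cn} asked for a version with arbitrary divisors. Using \cite{bbs}, they obtained a partial result for tori when the first divisor contains the origin; it gives no relation between the two divisors. We obtain the full conclusion of their analytic theorem for groups of large rank.

Put $\kappa(A)=1$ if the semi-abelian variety $A$ is a torus, and $\kappa(A)=2$ otherwise.

\begin{thm}\label{support}
For $i=1,2$ let $A_i$ be a semi-abelian variety over $k$, let $D_i$ be a geometrically irreducible reduced divisor on $A_i$ with $\st(D_i)=\{0\}$, and let $f_i:\Z^r\to A_i(\OS)$ be a homomorphism with Zariski dense image. Suppose that $f_1$ is injective and that
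$$r>\kappa(A_1\times A_2)\,(\dim A_1+\dim A_2).$$
\begin{enumerate}
\item[{\rm (i)}] Assume that for all but finitely many $n\in\Z^r$
\begin{equation}\label{incl}
\supp f_1(n)^*\I(D_1)\subset\supp f_2(n)^*\I(D_2).
\end{equation}
Then there is an isogeny $\phi:A_1\to A_2$ with $\phi\circ f_1=f_2$ and $D_1\subset\phi^*D_2$.
\item[{\rm (ii)}] If the supports in \eqref{incl} are equal, then $\phi$ is an isomorphism and $D_1=\phi^*D_2$.
\end{enumerate}
\end{thm}

This is deduced from the next theorem, which plays the part of the codimension two estimate of \cite{y04} and \cite{nwy}.

\begin{thm}\label{sieve}
Let $A$ be a semi-abelian variety over $k$ and let $f:\Z^r\to A(\OS)$ be a homomorphism. Assume that for every semi-abelian subvariety $B\subsetneq A$ over $\Qb$ the image of $\Z^r$ in $A/B$ has rank greater than $\kappa(A)\dim A/B$. Let $Z\subset A$ be closed of codimension at least two. Then for every $\epsilon>0$ there is a finite set $S'$ of primes such that
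$$\supp f(n)^*\I(Z)\subset S'$$
for all $n\in\Z^r$ outside a set of upper density at most $\epsilon$.
\end{thm}

{\bf N.B.} (i) For instance, the prime factors of $\gcd(2^l3^m5^n-1,\,7^l11^m13^n-1)$ are bounded on a set of triples of density as close to $1$ as one wishes. This is a higher rank form of the conjectures of Ailon--Rudnick \cite{ar} and Silverman \cite{sil}. For tori, the theorems of \cite{bcz} and \cite{lev} bound the logarithm of the g.c.d.\ by $\epsilon$ times the height. For function fields see \cite{bct} and \cite{gao}.

(ii) We do not prove the case $r=1$ of Theorems \ref{support} and \ref{sieve}, which is the case originally asked for.

(iii) A proof of Vojta's conjecture was announced by Alp\"oge in December 2026, as reported in \cite{ann}. Nothing here depends on it. The truncated form of that conjecture should give Theorem \ref{support} in every rank. Its error term, $\epsilon$ times the height, is too large for a direct application to Theorems \ref{main} and \ref{sieve}.

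\medskip
The common principle is that $L$ translates of a subvariety of codimension two lie on a hypersurface of degree $O(\sqrt L)$. We take this saving from \cite{y04} and \cite{nwy}, where it is applied to jets instead of translates; a related dimension count is used in \cite{lev}. Neither Theorem \ref{main} nor Theorem \ref{sieve} uses the Subspace Theorem.

\section{Notation.}

The absolute values $|\cdot|_v$ of $k$ are normalized so that the product formula holds and $h(z)=\sum_v\log^+|z|_v$ is the absolute logarithmic height. We put
$$\den(z)=\sum_{v\notin S}\log^+|z|_v .$$
This vanishes exactly on $\OS$, and it does not change when $k$ is enlarged. For a non-zero vector $y$ we write $\|y\|_v$ for the maximum norm and $h(y)=\sum_v\log\|y\|_v$ for the projective height. Densities refer to the intervals $[1,N]$ in $\N$ and to the cubes $\B(N)=\Z^r\cap[-N,N]^r$ in $\Z^r$.

\medskip
(a) Holonomic sequences are closed under sums, products, restriction to arithmetic progressions and interlacing \cite{sta}. Let $\mathcal S$ be the ring of $\Qb$-valued sequences, two sequences being identified if they agree for large $n$. It contains $K=\Qb(t)$, where $t$ is the sequence $n\mapsto n$. The shift $\sigma$ is an automorphism of $\mathcal S$. We call a $K$-subalgebra $R\subset\mathcal S$ a {\it recurrence ring} if it has the following properties.
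\begin{itemize}
\item[(R1)] $R$ is generated by a finite dimensional $K$-subspace $R_1\ni1$ with $\sigma R_1=R_1$.
\item[(R2)] For every $j\geq1$, the only ideals $I$ with $\sigma^jI\subset I$ are $0$ and $R$.
\item[(R3)] $R\cong K\otimes\Qb[G]$ as a $K$-algebra, for a connected linear algebraic group $G$.
\end{itemize}
By (R3), $R$ is a regular domain and $K$ is algebraically closed in its field of fractions. Moreover its divisor class group is finite \cite[\S6]{san}.

\begin{lem}\label{pv}
Let $a,b\in\mathcal S$ be holonomic. There is a $q\geq1$ such that, for every $r$, the sequences $a(qn+r)$ and $b(qn+r)$ lie in a common recurrence ring.
\end{lem}

\begin{pf}
We use the Picard--Vessiot theory of \cite[Theorem 1.13, Corollary 1.16, Propositions 1.20 and 4.1]{ps}. It shows that $a$ and $b$ lie in a ring $\mathcal R\subset\mathcal S$ which satisfies (R1), has no non-trivial $\sigma$-stable ideal, and is isomorphic to $K\otimes\Qb[\mathcal G]$ for a linear algebraic group $\mathcal G$. Further, $\mathcal R$ is a product of $q$ domains which $\sigma$ permutes cyclically.

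The corresponding idempotents are therefore the indicator functions of the classes modulo $q$. After reindexing, each factor satisfies (R1), (R3), and (R2) for $j=1$. If $I\neq0$ is stable under $\sigma^j$, then $I\cdot\sigma I\cdots\sigma^{j-1}I$ is non-zero and $\sigma$-stable. This gives (R2) in general.
\end{pf}

If an element $u$ of a recurrence ring $R$ vanishes on a class modulo $l$, then $u\cdot\sigma u\cdots\sigma^{l-1}u=0$, so $u=0$. Thus restriction to a class maps $R$ isomorphically onto a recurrence ring, and turns $\sigma^l$ into $\sigma$.

\medskip
(b) A semi-abelian variety $A$ over $k$ is regarded as a group scheme over $\OS$, with $S$ sufficiently large. For a closed subset $Z\subset A$ let $\I(Z)$ be the ideal of its closure in this model. For $g\in A(\OS)$, the set $\supp g^*\I(Z)$ consists of the primes $\p\notin S$ such that $g$ reduces into $Z$ modulo $\p$. We write $\st(Z)=\{x\in A(\Qb);\ x+Z=Z\}$. Enlarging $k$ or $S$ does not affect the proofs of Theorems \ref{support} and \ref{sieve}.

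\section{A key lemma.}

In this section and the next, $R$ is a recurrence ring of dimension $d$. Let $x=(x_0,\ldots,x_m)$ be a basis of $R_1$ with $x_0=1$. Then $x(n+1)=\Theta(n)x(n)$ for $n\geq n_0$, where $\Theta\in{\rm GL}_{m+1}(K)$. We take $n_0$ so large that all the fixed matrices below are regular and invertible, and all the fixed identities hold, at every $n\geq n_0$. Only such $n$ are considered. The recurrence gives $h(x(n))=O(n\log n)$.

We first need a uniform version of the known fact that the zeros of a non-zero element of $R$ have density zero (cf.\ \cite{bez89}, \cite{bgt}).

\begin{lem}\label{zeros}
Let $\delta=3^{-d}$. If $P\in\Qb[t,X_0,\ldots,X_m]$ has total degree at most $\Delta$ and $P(t,x)\neq0$ in $R$, then $P(n,x(n))=0$ for only $O(\Delta N^{1-\delta})$ integers $n\leq N$. The implied constant does not depend on $P$.
\end{lem}

\begin{pf}
Let $Y$ be the variety defined by the kernel of $\Qb[t,X]\to R$. It is irreducible of dimension $d+1$ and contains the points $z_n=(n,x(n))$. The birational self-map $\varphi(t,X)=(t+1,\Theta(t)X)$ of $Y$ sends $z_n$ to $z_{n+1}$. By B\'ezout's theorem it suffices to show that an irreducible $W\subsetneq Y$ of dimension $i$ and degree $\Delta$ contains $O(\Delta N^{1-3^{-i}})$ points $z_n$ with $n\leq N$.

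We use induction on $i$. The assertion is clear if $t$ is constant on $W$. Otherwise $W$ defines a non-zero prime ideal of $R$, so $\varphi^j(W)\not\subset W$ for all $j\geq1$ by (R2). Now $W$ is cut out by equations of degree at most $\Delta$, and $\varphi^j$ has degree $O(j)$. Hence the points $z_n$ with $z_{n+j}\in W$ lie on a hypersurface of degree $O(j\Delta)$ which does not contain $W$. By induction there are $O(j\Delta^2N^{1-3^{1-i}})$ integers $n\leq N$ with $z_n,z_{n+j}\in W$.

For any real $J>0$, at most $N/J$ of the gaps between successive visits to $W$ exceed $J$. The number of visits is therefore at most
$$1+N/J+O(J^2\Delta^2N^{1-3^{1-i}}).$$
Take $J=N^{3^{-i}}\Delta^{-2/3}$.
\end{pf}

Now fix $\alpha,\beta\in R$, and let $V$ be the $K$-span of the $\sigma^j\beta$, $j\geq0$. We assume that
\begin{align}
\label{coprime}
&\beta\hbox{ is neither zero nor a unit, and }\alpha,\beta\hbox{ vanish on no common divisor;}\\
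\label{span}
&\hbox{for every }l\geq1\hbox{ the elements }\sigma^{lj}\beta,\ j\geq0,\hbox{ span }V.
\end{align}
Let $R_D$ be the span of the products of $D$ elements of $R_1$. Replacing $R_1$ by some $R_D$, we may suppose that $\alpha,\beta\in R_1$. Put $s=\dim V$ and
$$y(n)=(\beta(n),\ldots,\beta(n+s-1)),\qquad H(n)=h(y(n)).$$
The coordinates of $y$ form a basis of $V$, and $y(n+1)=B(n)y(n)$ with $B\in{\rm GL}_s(K)$. Hence $H(n+1)\leq H(n)+O(\log n)$.

By (R2) we have $\sigma\beta/\beta\notin K$, so that
\begin{equation}\label{transc}
\sigma\beta/\beta\hbox{ is transcendental over }K.
\end{equation}
Fix forms $g_1,\ldots,g_e\in K[X]$ generating the ideal of homogeneous relations among the $x_i$. We enlarge $k$ so that the $x(n)$ and all these data are defined over $k$.

\begin{klem}\label{key}
There are $\eta>0$ and numbers $\gamma(n)\geq0$ with $\sum_{n\leq N}\gamma(n)=O(N^{2-\eta})$, such that whenever $\beta(n)\neq0$,
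$$\den\bigl(\alpha(n)/\beta(n)\bigr)\geq H(n)-\gamma(n).$$
\end{klem}

\begin{pf}
If $\beta(n)=0$, put $\gamma(n)=0$. Otherwise set
$$\lambda_v(n)=\log\frac{\|y(n)\|_v}{|\beta(n)|_v},\qquad
\gamma_v(n)=\begin{cases}\lambda_v(n)& (v\in S),\\[2pt]
\log^+\dfrac{\|y(n)\|_v}{\max\{|\alpha(n)|_v,|\beta(n)|_v\}}& (v\notin S),\end{cases}$$
and $\gamma(n)=\sum_v\gamma_v(n)$. Then $0\leq\gamma_v\leq\lambda_v$ and $\sum_v\lambda_v=H$. For $v\notin S$ we have $\lambda_v\leq\gamma_v+\log^+|\alpha/\beta|_v$. This gives the stated inequality, and it remains to bound the mean of $\gamma$.

Let $L=\lceil N^{\eta_0}\rceil$, with $\eta_0>0$ to be fixed at the end. Call an element of $k(t)$ {\it small} if it is a quotient of two polynomials of degree $L^{O(1)}$ whose coefficients are algebraic integers with all conjugates bounded by $\exp(L^{O(1)})$. Quotients, sums and products of $L^{O(1)}$ small functions are small. So are determinants of size $L^{O(1)}$ with small entries. For $j\leq L^{O(1)}$, the entries of $\Theta(t+j-1)\cdots\Theta(t)$ and of $B(t+j-1)\cdots B(t)$ are small. None of the exponents $O(1)$ depends on $\eta_0$ or $N$.

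\begin{cl}\label{genpos}
There is a set $J$ of $L$ integers in $[0,L^{O(1)}]$ such that any $s$ of the elements $\sigma^j\beta$, $j\in J$, form a basis of $V$.
\end{cl}

For $i<s$ let $\nu_i$ be the largest number of $j\in[0,T]$ for which $\sigma^j\beta$ lies in a single subspace $W\subset V$ of dimension at most $i$. If $W$ contains some $\sigma^j\beta$, then $\sigma^{-l}W\neq W$ for all $l\geq1$ by \eqref{span}. Thus $W\cap\sigma^{-l}W$ has smaller dimension. Counting gaps as before, we get $\nu_i\leq1+T/U+U\nu_{i-1}$ for every $U>0$. Since $\nu_0=0$, it follows that $\nu_i=O(T^{1-2^{-i}})$. We now choose the elements of $J$ one by one. At each step we must avoid at most $L^s$ proper subspaces, and this is possible with $T=L^{O(1)}$. This proves the claim.

\begin{cl}\label{aux}
There are $D=O(\sqrt L)$, a constant $c_0$, and forms $P,U_j,V_j$ in $x$ with small coefficients, of degrees $D,D+c_0,D+c_0$, such that $P\neq0$ in $R$ and
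$$P=U_j\,\sigma^j\alpha+V_j\,\sigma^j\beta\qquad(j\in J).$$
\end{cl}

Let $I=(\alpha,\beta)$. We have $\dim R_D\gg D^d$. By \eqref{coprime}, either $I=R$ or $\dim R/I\leq d-2$, so $I\cap R_D$ has codimension $O(D^{d-2})$ in $R_D$. As $\sigma R_D=R_D$, the $L$ subspaces $\sigma^j(I\cap R_D)$ have a common element $P\neq0$ for some $D=O(\sqrt L)$. The ideal $\bigoplus(I\cap R_D)$ of the noetherian ring $\bigoplus R_D$ is finitely generated. Hence $I\cap R_D\subset\alpha R_{D+c_0}+\beta R_{D+c_0}$ with $c_0$ independent of $D$. This gives the required identities.

To make the coefficients small, write $P$ in a basis of $R_D$ consisting of monomials. Let $\alpha_j,\beta_j$ be the linear forms representing $\sigma^j\alpha,\sigma^j\beta$. Our identities amount to identities of forms
$$X_0^{c_0+1}P=U_j\alpha_j+V_j\beta_j+\sum_lW_{jl}\,g_l\qquad(j\in J)$$
in $K[X]$. This is a linear system of size $L^{O(1)}$, with small coefficients, for the coefficients of $P,U_j,V_j,W_{jl}$. By Cramer's rule its solution space has a basis of vectors with small entries. One of them has $P\neq0$, which proves the claim. In this form the identities can be evaluated at every $n\geq n_0$ which is not a pole of a coefficient.

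\medskip
Let $\mathcal U$ consist of the following $L^{O(1)}$ small functions: the coefficients just obtained; those expressing $\sigma^jy$, $j\in J$, in terms of $x$; and those expressing $\sigma^jy$, $j\in J$, in each of the bases of Claim \ref{genpos}. Call $n\leq N$ {\it good} if it is not a pole of any $u\in\mathcal U$, and $P(n)\prod_{j\in J}\beta(n+j)\neq0$. By Lemma \ref{zeros} all but $L^{O(1)}N^{1-\delta}$ of the $n\leq N$ are good.

Fix a good $n$. Let the integer $L_1=L^{O(1)}$ bound the number of terms in each of the above expressions, and put
$$\xi_v=\log^+|L_1|_v+\max_{u\in\mathcal U}\log^+|u(n)|_v .$$
Then $\sum_v\xi_v\leq L^{O(1)}\log N$.

For every $J'\subset J$ with $s$ elements and every $j\in J$ we have
$$\|y(n+j)\|_v\leq e^{\xi_v}\max_{i\in J'}|\beta(n+i)|_v .$$
Taking for $j$ the index at which the maximum is attained, we see that $\lambda_v(n+j)\leq\xi_v$ for some $j\in J'$. So fewer than $s$ of the numbers $\lambda_v(n+j)$ exceed $\xi_v$, and
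\begin{equation}\label{summax}
\sum_{j\in J}\gamma_v(n+j)\leq s\max_{j\in J}\gamma_v(n+j)+L\xi_v .
\end{equation}

For every $v$ we have $\|x(n)\|_v\geq1$ and $|P(n)|_v\leq e^{\xi_v}\|x(n)\|_v^D$. If $v\notin S$ and $\gamma_v(n+j)>0$, then
$$\max\{|\alpha(n+j)|_v,|\beta(n+j)|_v\}=e^{-\gamma_v(n+j)}\|y(n+j)\|_v\leq e^{\xi_v-\gamma_v(n+j)}\|x(n)\|_v .$$
By Claim \ref{aux} we obtain, for every $v\notin S$,
$$\log|P(n)|_v\leq2\xi_v+(D+c_0+1)\log\|x(n)\|_v-\max_{j\in J}\gamma_v(n+j).$$
The product formula for $P(n)$ now gives
$$\sum_{v\notin S}\max_{j\in J}\gamma_v(n+j)\ll\sqrt L\,N\log N+L^{O(1)}\log N .$$
We may suppose that $\max J\leq N$. For each $v\in S$ we then use $\gamma_v(n+j)\leq H(n+j)\ll N\log N$. Together with \eqref{summax} this yields
$$\sum_{j\in J}\gamma(n+j)\ll\sqrt L\,N\log N+L^{O(1)}\log N .$$

Sum over the good $n$, use $\gamma\leq H\ll N\log N$ for the remaining terms, and divide by $L$. We get
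$$\sum_{n\leq N}\gamma(n)\ll L^{-1/2}N^2\log N+L^{O(1)}N^{2-\delta}\log N .$$
It suffices to take $\eta_0$ small.
\end{pf}

\section{Proof of Theorem \ref{main}.}

The Key Lemma is of use only if $H(n)$ is large. Lower bounds for $h(\beta(n))$ were studied by Bell, Nguyen and Zannier \cite{bnz}. We need the projective height, which can be much smaller; for $\beta(n)=n!$ it vanishes. We keep the assumptions of \S3 and fix an embedding $k\subset\C$.

\begin{lem}\label{growth}
There is a sequence $\psi(n)>0$ such that $1/\psi$ is holonomic over $\C$ and $\|y(n)\|=\psi(n)e^{o(n)}$.
\end{lem}

\begin{pf}
By the formal classification of difference systems (\cite{pra}, \cite[Ch.~6]{ps}) there are $p\geq1$ and $T\in{\rm GL}_s(\C((t^{-1/p})))$ such that $T(t+1)^{-1}B(t)T(t)$ is block diagonal, with blocks $\lambda t^{\mu}(1+O(t^{-1/p}))$, $\lambda\in\C^*$, $p\mu\in\Z$. Replace $T$ by a truncation of high order and put $z(n)=T(n)^{-1}y(n)$. Then $\|z(n)\|=n^{O(1)}\|y(n)\|$.

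Collect the blocks with the same pair $(\mu,|\lambda|)$, and order these pairs increasingly in the lexicographic order. Let $z_1,z_2,\ldots$ be the corresponding parts of $z$, and put $\chi_i(n)=|\lambda_i|n^{\mu_i}$. Then
$$\|z_i(n+1)\|=(1+o(1))\chi_i(n)\|z_i(n)\|+o(\chi_1(n))\|z(n)\| .$$
We argue as in Poincar\'e's theorem. The largest index $i$ with $\|z_i(n)\|=\|z(n)\|$ is non-decreasing for large $n$, hence eventually constant. For this index, $\|z(n+1)\|/\|z(n)\|\sim\chi_i(n)$. So we may take $\psi(n)=(\lfloor n/p\rfloor!)^{p\mu_i}\lambda^n$ with a suitable $\lambda>0$.
\end{pf}

Put $u_0(n)=\beta(n)/\psi(n)$ and $u_1(n)=\beta(n+1)/\psi(n)$.

\begin{lem}\label{interp}
For every $\theta>0$ there is an integer $q\geq1$ with the following property. For every large integer $N$, putting $M=N/q$, there are entire functions $U_0,U_1$ such that $|U_i(w)|\leq e^{4\theta M}$ for $|w|\leq M$, and
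$$u_i(N+qj)=U_i(j)+O(e^{-M})\qquad(j\in\Z,\ 0\leq j\leq M).$$
\end{lem}

\begin{pf}
The series $\sum u_i(n)z^n$ converge in the unit disc and satisfy linear differential equations with polynomial coefficients. For some $c>0$ they therefore extend holomorphically to the disc $|z|<e^{2c}$, slit radially outwards from finitely many points $\omega$ of modulus $1$. By Dirichlet's theorem there is a $q\geq1/c$ such that $\omega^q=e^{\sqrt{-1}\theta_\omega}$ with $|\theta_\omega|\leq\theta$ for all $\omega$.

Apply Cauchy's formula on the circle $|z|=e^c$, indented around each slit along a path $z=\omega e^\zeta$ with $\zeta$ within distance $\theta/q$ of the segment $[0,c]$. This gives
$$u_i(n)=\sum_\omega\omega^{-n}G_{i,\omega}(n)+O(e^{-cn}),$$
where $G_{i,\omega}(w)$ is the integral of $e^{-w\zeta}$ against a finite measure on that path. It is entire, and it is $O(e^{\theta|w|/q})$ for $\Re w\geq0$. Take
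$$U_i(w)=\sum_\omega\omega^{-N}e^{-\sqrt{-1}\theta_\omega w}G_{i,\omega}(N+qw).$$
\end{pf}

The next lemma is in the spirit of P\'olya's theorem on integer-valued entire functions. We prove it with Laurent's interpolation determinants \cite{lau}.

\begin{lem}\label{height}
For every $\rho\in(0,1)$ there is an $\epsilon>0$ such that the set of $n$ with $H(n)\leq\epsilon n$ has upper density at most $3\rho$.
\end{lem}

\begin{pf}
We shall choose a large integer $E$ and then a small $\theta>0$. Let $q,N,M$ be as in Lemma \ref{interp}, and put
$$\mathcal J=\{j\in\Z;\ 0\leq j\leq M/3,\ H(N+qj)\leq\theta M\}.$$
It suffices to prove that $\#\mathcal J<\rho M$ for all large $N$. Indeed, applying this to $q$ consecutive values of $N$, we find at most $\rho N+O(1)$ integers $n\in[N,4N/3]$ with $H(n)\leq\theta n/(2q)$.

Suppose then that $\#\mathcal J\geq\rho M$ for arbitrarily large $N$. Put
$$s_E=(E+1)^s,\qquad D=\lfloor\rho M/(2s_E)\rfloor,\qquad L=(E+1)D\leq M,$$
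and $\mathcal J'=\mathcal J+\{0,\ldots,s_E\}$. For large $N$, every $j\in\mathcal J'$ satisfies $j\leq M/2$ and $H(N+qj)\leq2\theta M$. Consider the matrix
\begin{equation}\label{matrix}
\left(\binom jl\,u_0(N+qj)^{E-i}\,u_1(N+qj)^i\right),
\end{equation}
with rows indexed by $j\in\mathcal J'$ and columns by $0\leq l<D$, $0\leq i\leq E$.

\begin{cl}
The matrix \eqref{matrix} has rank $L$.
\end{cl}

Otherwise some $F=\sum_iQ_i(t)\beta^{E-i}(\sigma\beta)^i$ vanishes at $N+qj$ for all $j\in\mathcal J'$, where the $Q_i\in k[t]$ have degree less than $D$ and are not all zero. By \eqref{transc} the $\beta^{E-i}(\sigma\beta)^i$ are linearly independent over $K$. In particular $F\neq0$.

Complete these elements to a basis $w$ of the span of the monomials of degree $E$ in $y$. This basis has at most $s_E$ elements, and $w(n+q)=C(n)w(n)$ for an invertible matrix $C$ over $K$ independent of $N$. Write $F=f_0\cdot w$ with a row vector $f_0$, and put $f_{i+1}(t)=f_i(t+q)C(t)$. Then $F(n+qi)=f_i(n)\cdot w(n)$ for $n\geq N$.

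The $K$-span $\mathcal W$ of the $f_i$ has a basis $f_0,\ldots,f_{r-1}$ with $r\leq s_E$. A non-zero maximal minor of this basis has at most $s_ED+O(1)<\#\mathcal J$ zeros. So there is an $n=N+qj$, $j\in\mathcal J$, at which $f_0(n),\ldots,f_{r-1}(n)$ are linearly independent.

Let $\mathcal W(n)$ be the space of values at $n$ of those vectors of $\mathcal W$ which are regular at $n$. It has dimension $r$, so it is spanned by $f_0(n),\ldots,f_{r-1}(n)$ and annihilates $w(n)$. The map $f(t)\mapsto f(t+q)C(t)$ preserves $\mathcal W$. Hence
$$\mathcal W(n+q)\cdot w(n+q)=\mathcal W(n+q)C(n)\cdot w(n)\subset\mathcal W(n)\cdot w(n)=0 .$$
By induction $F(n+qi)=0$ for all $i\geq0$. This contradicts $F\neq0$, and the claim follows.

\medskip
Let $\Delta$ be a non-zero minor of \eqref{matrix} of size $L$. For $|w|\leq M$, $l<D$ and large $N$ we have
$$\left|\binom wl\right|\leq(2eM/D)^D\leq\Lambda:=(12s_E/\rho)^D .$$
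If the row of index $j$ is multiplied by $\psi(N+qj)^E$, its entries become elements of $k$, namely binomial coefficients times monomials of degree $E$ in $y(N+qj)$. The product formula and Lemma \ref{growth} therefore give
\begin{equation}\label{lower}
\log|\Delta|\geq-[k:\Q]\,L\,(\log\Lambda+2E\theta M)-o(M^2).
\end{equation}

On the other hand, put $\Lambda'=\Lambda e^{4E\theta M}$. By Lemma \ref{interp}, each column of \eqref{matrix} consists, up to $O(\Lambda'e^{-M})$, of the values at $j\in\mathcal J'$ of a holomorphic function bounded by $\Lambda'$ on $|w|\leq M$. On $|w|\leq M/2$ this function differs from the sum of the first $\lfloor L/2\rfloor$ terms of its Taylor series by $O(2^{-L/2}\Lambda')$. Thus \eqref{matrix} is the sum of a matrix of rank at most $L/2$ with entries $O(\Lambda')$ and a matrix with entries $O(2^{-L/2}\Lambda')$. Expanding by columns, we get
\begin{equation}\label{upper}
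\log|\Delta|\leq L(\log\Lambda+4E\theta M)-\tfrac14L^2\log2+o(M^2).
\end{equation}

Compare \eqref{lower} with \eqref{upper}, divide by $LD$, and let $N\to\infty$. We obtain
$$\tfrac14(E+1)\log2\leq([k:\Q]+1)\left(\log\frac{12s_E}{\rho}+\frac{8Es_E\theta}{\rho}\right).$$
Since $\log s_E=s\log(E+1)$, this fails when $E$ is large and $\theta$ is then small.
\end{pf}

{\it Proof of Theorem \ref{main}.}
(ii) By Lemma \ref{pv} we may suppose that $a,b$ lie in a recurrence ring $R$. If $b=0$ we are in case (a), and if $a\in bR$ we are in case (b). Otherwise $a/b$ has a non-zero polar divisor on ${\rm Spec}\,R$, because $R$ is normal. Since the class group is finite, there is an $e\geq1$ such that $(a/b)^e=\alpha/\beta$ with $\alpha,\beta\in R$ satisfying \eqref{coprime}.

Choose $l\geq1$ so that the span of the $\sigma^{lj}\beta$ has the least possible dimension. It suffices to prove (c) on each class modulo $l$. After restriction to such a class, \eqref{span} holds as well.

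By Lemma \ref{zeros} we have $b(n)\beta(n)\neq0$ outside a set of density zero. For these $n$ the Key Lemma \ref{key} gives
$$e\cdot\den\bigl(a(n)/b(n)\bigr)\geq H(n)-\gamma(n).$$
For every $\epsilon>0$ the inequality $\gamma(n)>\epsilon n/2$ holds only on a set of density zero. Now (c) follows from Lemma \ref{height}.

(i) The hypothesis excludes (a) and (c). So $a/b$ is holonomic on every class modulo $q$, and hence holonomic. \hfill{\it Q.E.D.}

\begin{ex}{\rm
Take $a(n)=2^n+1$ and $b(n)=2^n+(-1)^n$. Then (b) holds for even $n$ and (c) for odd $n$. Thus the residue classes cannot be dispensed with, and the linear growth in (c) is best possible.}
\end{ex}

{\it Proof of Corollary \ref{cor}.}
(i) The sequence $a/b$ is holonomic and takes its values in the finitely generated group $\OS^*$. By B\'ezivin's extension \cite{bez86} of a theorem of P\'olya, such a sequence is eventually an interlacing of geometric progressions.

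(ii) We use two known results on power series over a number field.
\begin{itemize}
\item A series with $S$-integral coefficients and algebraic derivative is algebraic (Andr\'e; see \cite{and}, \cite{cl}).
\item The minimal differential equation of a $G$-function has rational exponents at $0$ (Chudnovsky and Katz; see \cite{dgs}).
\end{itemize}

Passing to residue classes, we may suppose that $b(n)=\sum_ip_i(n)\beta_i^n$ for large $n$, with non-zero polynomials $p_i$ and distinct $\beta_i$ generating a torsion-free group $\Gamma$. Let $g=\sum\frac{a(n)}{b(n)}x^n$ and $\vartheta=x\,d/dx$. Then
\begin{equation}\label{alg}
\sum_ip_i(\vartheta)\,g(\beta_ix)\quad\hbox{is algebraic.}
\end{equation}
By Theorem \ref{main}, $g$ generates a finite dimensional differential module $\mathcal M$ over $\Qb(x)$.

Call a simple differential module {\it elementary} if its solutions are algebraic, or if it is the module of some $x^\mu$. We show that all composition factors of $\mathcal M$ are elementary.

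The group $\Gamma$ acts on isomorphism classes of simple modules through $x\mapsto\beta x$. If a class is fixed by some $\beta\neq1$, its finite set of non-apparent singularities in $\G_m$ is empty. Likewise its exponential parts at $0$ and $\infty$ are zero. It is then regular singular with cyclic monodromy, so it is the module of some $x^\mu$. Hence $\Gamma$ acts freely on the non-elementary classes.

Give $\Gamma$ a total group order, and let $\beta_1$ be the largest $\beta_i$. If $\mathcal M$ has a non-elementary factor $\mathcal N$, we can choose it so that $\beta^*\mathcal N$ is not a factor of $\mathcal M$ for any $\beta>1$. Then $\beta_1^*\mathcal N$ is not a factor of $\beta_i^*\mathcal M$ for $i\neq1$. By \eqref{alg} it is not a factor of the submodule of $\beta_1^*\mathcal M$ generated by $p_1(\vartheta)g(\beta_1x)$. The quotient of $\beta_1^*\mathcal M$ by this submodule is generated by an element killed by $p_1(\vartheta)$, so its factors are elementary. This is a contradiction.

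Let $F$ be the algebraic closure of $\Qb(x)$ in the field of Puiseux series, and suppose that $g\notin F$. The non-zero module $(F+F\mathcal M)/F$ has only composition factors of type $x^\mu$ over $F$. So there is a $w\in F+F\mathcal M$ with $w\notin F$ and $(\vartheta-\mu)w\in F$ for some $\mu\in\Qb$. By Eisenstein's theorem, $w$ has $S$-integral coefficients after enlarging $k$ and $S$. Substituting a power of $x$ for $x$ and multiplying by a monomial, we may suppose that $w$ is a power series.

If $\mu\in\Q$, then $x^{-\mu}w$ has an algebraic derivative. After one more such substitution and the removal of a polar part, the first result above shows that it is algebraic. If $\mu\notin\Q$, the coefficients of $w$ are those of an algebraic series divided by $n-\mu$. They grow at most exponentially at the places of $S$, so $w$ is a $G$-function. Its module has the module of $x^\mu$ as a quotient, contrary to the second result. Both cases are impossible, so $g\in F$. \hfill{\it Q.E.D.}

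\section{Proof of Theorem \ref{sieve}.}

As in Ekedahl's sieve \cite{eke}, the difficulty lies with the large primes. We handle them by an analogue, modulo primes, of the proof of the six exponentials theorem.

We may assume that $d=\dim A\geq2$. Fix an immersion of $A$ into a projective space over $\OS$. In this section $R_D$ is the part of degree $D$ of the homogeneous coordinate ring over $k$ of the closure of $A$. We give it a basis of monomials. Its dimension $M_D$ is a polynomial of degree $d$ in $D$ for large $D$.

Put $\kappa=\kappa(A)$. Then $h(f(n))\ll1+|n|^\kappa$ (see \cite{ser}). Since addition is a morphism, $h(z+z')\ll1+h(z)+h(z')$ on $A(\Qb)$. By hypothesis there is a $\rho>\kappa$ such that $\Z^r$ has rank at least $\rho\dim A/B$ in every $A/B$. Put $\theta=\kappa/\rho<1$.

\begin{lem}\label{basis}
There is a constant $c_1$ such that for every $D\geq1$ there is a set $X_D\subset\B(c_1D^{1/\rho})$ of $M_D$ elements for which evaluation at the points $f(x)$, $x\in X_D$, is injective on $R_D$.
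\end{lem}

\begin{pf}
We use Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{phi}. It states that if $\Sigma\ni0$ is finite and a non-zero element of $R_D$ vanishes on all sums of $d$ elements of $\Sigma$, then $\#((\Sigma+B)/B)\ll D^{\dim A/B}$ for some connected algebraic subgroup $B\neq A$. For $\Sigma=f(\B(T))$ the left side is at least $T^{\rho\dim A/B}$. Hence no non-zero element of $R_D$ vanishes on $f(\B(c_1D^{1/\rho}))$ if $c_1$ is large. Now select $M_D$ independent evaluations.
\end{pf}

\begin{lem}\label{points}
For $a\in A(k)$ and $D\geq1$ there is a Galois stable set of $O(D^{d-2})$ points of $Z+a$, of height $O(h(a)+\log2D)$, such that every element of $R_D$ vanishing at these points vanishes on $Z+a$. The constants do not depend on $a$.
\end{lem}

\begin{pf}
We may suppose that $Z$ is irreducible over $k$, of dimension $e\leq d-2$. Fix a dense affine open set $Z^0\subset Z$ and a finite surjection $Z^0\to\mathbf A^e$. The points of $Z^0$ above the grid $\{0,\ldots,CD\}^e$ number $O(D^e)$ and have height $O(\log2D)$.

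Addition on $A$ is given by finitely many systems of polynomials. So if $P\in R_D$ does not vanish on $Z+a$, the $z\in Z^0$ with $P(z+a)=0$ lie in a proper hypersurface section of degree $O(D)$. Its image lies in a hypersurface of $\mathbf A^e$ of degree $O(D)$, which cannot contain the grid if $C$ is large.
\end{pf}

{\it Proof of Theorem \ref{sieve}.}
Let $N$ be large. For a prime $\p\notin S$ put
$$\Omega_\p=\{n\in\B(N);\ \p\in\supp f(n)^*\I(Z)\},\qquad\mu_\p=\#\Omega_\p/\#\B(N).$$
If $x+a\in\Omega_\p$, then every $\p$-integral form vanishing on $Z-f(a)$ vanishes at $f(x)$ modulo $\p$.

Let $a_1,a_2,\ldots$ be independent uniformly distributed elements of $\B((c_1+1)N)$. For $x\in\B(c_1N)$ and $\Omega\subset\B(N)$, the probability that $x+a_i\in\Omega$ is $\tau\,\#\Omega/\#\B(N)$. Here $\tau\leq1$ is the ratio of the cardinalities of the two cubes, and $\tau\gg1$.

\begin{cl}\label{freq}
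There is a constant $c_2\geq1$ such that for $1\leq D\leq N^\rho$
$$\sum_{\mu_\p\geq c_2D^{-2}}\log{\rm N}\p\ll D^{1+\theta}.$$
\end{cl}

Consider the invertible matrix formed by the values of the basis of $R_D$ at the $f(x)$, $x\in X_D$. Let $\mu_\p\geq c_2D^{-2}$ and $T=\lceil1/(\tau\mu_\p)\rceil$. Each $x\in X_D$ satisfies $x+a_i\in\Omega_\p$ for some $i\leq T$ with probability greater than $1/2$. We can therefore fix $a_1,\ldots,a_T$ so that this happens for at least half of the $x\in X_D$.

By Lemma \ref{points}, the elements of $R_D$ vanishing on all the $Z-f(a_i)$ form a subspace of codimension $O(TD^{d-2})$. This is at most $M_D/4$ if $c_2$ is large. The reduction of this subspace modulo $\p$ has the same codimension. Choose coordinates of the $f(x)$ which are primitive at $\p$. Then at least $M_D/2$ rows of our matrix span a space of dimension at most $M_D/4$ modulo $\p$. So the determinant has order at least $M_D/4$ at $\p$. Since $h(f(x))\ll D^\theta$ on $X_D$, the product formula gives
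$$\frac{M_D}4\sum_{\mu_\p\geq c_2D^{-2}}\log{\rm N}\p\ll M_D\,(D^{1+\theta}+\log M_D),$$
and the claim follows.

\medskip
Let $D^*$ be the largest power of $2$ not exceeding $N^\rho$. Call $\p$ {\it frequent} if $\mu_\p\geq c_2(D^*)^{-2}$, and {\it rare} otherwise. Applying Claim \ref{freq} to the powers of $2$, we get
\begin{equation}\label{fsum}
\sum_{\p\ {\rm frequent}}\mu_\p\log{\rm N}\p\ll\sum_{i\geq0}2^{i(\theta-1)}\ll1,
\end{equation}
uniformly in $N$.

Let $\mathcal E$ be the union of the $\Omega_\p$ with $\p$ rare, and let $\xi=\#\mathcal E/\#\B(N)$. We show that $\xi\to0$ as $N\to\infty$. For each $n\in\mathcal E$ select a rare prime $\p(n)$ with $n\in\Omega_{\p(n)}$. Fix $\rho'$ with $\kappa<\rho'<\rho$, and put $D=\lceil N^{\rho'}\rceil$ and $T=\lfloor c_3D^2\rfloor$ with $c_3>0$ small.

By Lemma \ref{points}, vanishing on $\bigcup_{i\leq T}(Z-f(a_i))$ amounts to a Galois stable system of at most $M_D/2$ linear conditions on $R_D$, each of height $O(DN^\kappa)$. The space of solutions has dimension at least $M_D/2$ and height $O(M_DDN^\kappa)$. By Siegel's lemma \cite{bv}, a non-zero subspace $U$ contains a non-zero vector of height at most $h(U)/\dim U+O(1)$. We thus obtain a solution $P\neq0$, depending on $a_1,\ldots,a_T$, with $h(P)\ll DN^\kappa$.

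Now choose $x$ uniformly in $X_{D^*}$, independently of the $a_i$. Evaluation on $X_{D^*}$ is injective on $P\cdot R_{D^*-D}$. Hence $P(f(x))=0$ with probability at most $1-M_{D^*-D}/M_{D^*}=o(1)$.

Let $\nu\leq T$ be the number of distinct primes among the $\p(x+a_i)$ with $x+a_i\in\mathcal E$. If $P(f(x))\neq0$, the product formula gives
$$\nu\ll h(P)+D\,h(f(x))+\log M_D\ll DN^\kappa=o(T).$$
So the expectation of $\nu$ is $o(T)$.

On the other hand, $x+a_i\in\mathcal E$ with probability $\tau\xi$. Given this, the probability that another $x+a_{i'}$ lies in $\Omega_{\p(x+a_i)}$ is at most $Tc_2(D^*)^{-2}$, which is less than $1/2$ for large $N$. The expectation of $\nu$ is therefore at least $T\tau\xi/2$. Hence $\xi=o(1)$.

Combining this with \eqref{fsum}, we see that the $n$ for which $\supp f(n)^*\I(Z)$ contains a prime of norm greater than $y$ have upper density $O(1/\log y)$. It suffices to take $y$ large. \hfill{\it Q.E.D.}

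\section{The support problem.}

Besides Theorem \ref{sieve} we need the following theorem of Vojta \cite[Theorem 0.2]{voj}, due to Faltings for abelian varieties.

\begin{lem}\label{vojta}
Let $F\neq0$ be an effective divisor on a semi-abelian variety $A$ over $k$. The $S$-integral points of $A\setminus F$ lie in finitely many translates of proper semi-abelian subvarieties.
\end{lem}

{\it Proof of Theorem \ref{support}.}
(i) Put $\kappa=\kappa(A_1\times A_2)$ and $f=(f_1,f_2)$. Let $G\subset A_1\times A_2$ be the Zariski closure of $f(\Z^r)$; it need not be connected. The projections $p_i:G\to A_i$ are surjective. Hence $E_i=p_i^{-1}D_i$ is a divisor on $G$, and each of its components dominates $D_i$.

Among the connected algebraic subgroups $A\subset G$ with ${\rm rank}\,f^{-1}(A)>\kappa\dim A$, choose a minimal one. Such subgroups exist, since the identity component of $G$ is one. Put $\Lambda=f^{-1}(A)$. By minimality, the image of $\Lambda$ in $A/B$ has rank greater than $\kappa\dim A/B$ for every connected $B\subsetneq A$. In particular $f(\Lambda)$ is Zariski dense in $A$, and Theorem \ref{sieve} applies to $f:\Lambda\to A$. Since $f_1$ is injective, $p_1(A)\neq\{0\}$.

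\begin{cl}\label{contain}
$E_1\subset E_2$.
\end{cl}

Suppose that a geometrically irreducible component $F$ of $E_1$ is not contained in $E_2$. We enlarge $k$ so that $F$ is defined over $k$. As $\st(D_1)=\{0\}$ and $p_1(A)\neq\{0\}$, the divisor $F$ is not invariant under $A$. So $F$ dominates $G'/A$, where $G'$ is the component of $G$ containing $F$. It follows that, for $g$ in a dense open subset of $G'$, the set $F_g=(F-g)\cap A$ is a non-empty divisor on $A$, while
$$Z_g=((F\cap E_2)-g)\cap A$$
is empty or has codimension at least two in $A$. Fix such a $g$ of the form $f(n_0)$.

Enlarge $S$ so that these intersections commute with reduction modulo all $\p\notin S$. Let $n\in\Lambda$ be such that \eqref{incl} holds at $n+n_0$. If $f(n)$ reduces into $F_g$ modulo $\p$, then $f(n+n_0)$ reduces into $F$, and hence also into $E_2$. Thus
$$\supp f(n)^*\I(F_g)\subset\supp f(n)^*\I(Z_g).$$
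By Theorem \ref{sieve}, after enlarging $S$ once more, $f(n)$ is an $S$-integral point of $A\setminus F_g$ for a set of $n\in\Lambda$ of positive lower density. By Lemma \ref{vojta} these $n$ lie in finitely many cosets of subgroups of infinite index in $\Lambda$. This contradiction proves the claim.

\medskip
By Claim \ref{contain}, every component of $E_1$ is a component of $E_2$. So $p_2(E_1)$ is dense in $D_2$. As $E_1$ is invariant under ${\rm Ker}\,p_1$, we get $p_2({\rm Ker}\,p_1)\subset\st(D_2)=\{0\}$. Hence ${\rm Ker}\,p_1=\{0\}$, and $p_1$ is an isomorphism.

The homomorphism $\phi=p_2\circ p_1^{-1}$ is surjective, it satisfies $\phi\circ f_1=f_2$, and $D_1$ is a component of $\phi^*D_2$. The identity component of ${\rm Ker}\,\phi$ stabilizes each component of $\phi^*D_2$, so it is trivial. Thus $\phi$ is an isogeny.

(ii) By (i), $f_2=\phi\circ f_1$ is injective. We may therefore exchange the two indices, and we get $E_1=E_2$. Then $D_1=\phi^*D_2$ and ${\rm Ker}\,\phi\subset\st(D_1)=\{0\}$. \hfill{\it Q.E.D.}

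\begin{ex}{\rm
Let $A_1=A_2=\G_m$, $D_1=D_2=\{1\}$, $f_1(l,m,n)=2^l3^m5^n$ and $f_2=f_1^2$. Then \eqref{incl} holds and $\phi(x)=x^2$. So the isogeny in (i) need not be an isomorphism.}
\end{ex}

\end{document}
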